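\documentclass[a4paper, 12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{definition}{Definition}

\title{Cut-off for local shuffles on the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J10, 60B15, 20C30}
\keywords{Random walk on a group, symmetric group, cut-off phenomenon,
overhand shuffle, cyclic-to-random shuffle, Rudvalis shuffle}

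\begin{document}

\begin{abstract}
We give a criterion for a random walk on $S_n$ to have a cut-off at
$\frac{\log n}{2\gamma}$ steps, where $\gamma$ is the relaxation rate of a
single card. Neither conjugation invariance nor reversibility is assumed. As
applications we prove cut-off, with explicit constants, for the
cyclic-to-random shuffle, the overhand shuffle and the Rudvalis shuffle. The
main ingredient is a decorrelation estimate for up to $n^{1-\eta}$ cards, which
turns order-of-magnitude bounds on the Fourier transform into bounds with the
correct exponent.
\end{abstract}

\maketitle

\section{Introduction}

When a random walk on the symmetric group is generated by a conjugacy class, its
mixing time is decided by the fixed points. For many shuffles without this
symmetry a different principle is expected. The deck should be mixed once each
single card is uniform to within $n^{-1/2}$, this being the smallest bias that
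an average over $n$ cards can detect. Write $U$ for uniform measure on $S_n$ and
\[
 \|\mu-U\|_{T.V.}=\max_{A\subset S_n}|\mu(A)-U(A)|.
\]
A sequence of shuffles has a \emph{cut-off at $t_n$} if, for every fixed
$\delta>0$, the distance from $U$ tends to $1$ after
$\lfloor(1-\delta)t_n\rfloor$ steps and to $0$ after
$\lceil(1+\delta)t_n\rceil$ steps. Three classical test cases are the following.
\begin{itemize}
\item The \emph{cyclic-to-random shuffle}. At step $t$, exchange the card in
position $t \bmod n$ with the card in a uniformly random position.
\item The \emph{overhand shuffle} with parameter $0<p<1$. Cut the deck in each
gap between adjacent cards independently with probability $p$, and reverse each
of the resulting packets. (The physical shuffle also reverses the whole deck,
which does not affect the distance from $U$.)
\item The \emph{Rudvalis shuffle}. Move the top card to the bottom, and then
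exchange the two bottom cards with probability $\frac12$.
\end{itemize}
For these the principle makes the following prediction.

\begin{conjecture}\label{conj}
Each of the three shuffles has a cut-off at $\frac{\log n}{2\gamma}$, where
$\gamma$ is the exponential rate, per step, at which the position of a single
card approaches uniform.
\end{conjecture}

For conjugacy classes the theory is by now very complete. After the analysis of
random transpositions by Diaconis and Shahshahani \cite{DS}, cut-off was proved
for $k$ cycles with $k=o(n)$ by Hough \cite{hough}, and for general classes in
\cite{BS,OTT}; the profile is found in \cite{teyssier}. As Hough points out,
$L^2$ estimates for such walks pass to other shuffles through the comparison
method of Diaconis and Saloff-Coste \cite{DSC}. Comparison loses constant
factors, however, and so does not by itself locate a cut-off.

For the shuffles above the order of the mixing time has long been known. The
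cyclic-to-random shuffle appears in \cite{AD}, and models the key schedule of
the RC4 cipher \cite{mironov}. It mixes in order $n\log n$ steps
\cite{mironov,MPS,SZ}, and whether it has a cut-off is among the open problems
of \cite{LP}. The overhand shuffle takes order $n^2\log n$ steps
\cite{pemantle,jonasson}, and the Rudvalis shuffle takes order $n^3\log n$
\cite{hildebrand,wilson_rudvalis}. The lower bounds all rest on an
eigenfunction of a single card, following Wilson \cite{wilson}. Matching upper
bounds have been obtained for shuffles by adjacent transpositions: by Lacoin
\cite{lacoin} on a path, with extensions in \cite{NN,TY}, and recently by Defant
\cite{defant} on a cycle. See also \cite{HKS} for the exclusion process. We know
of no earlier proof of cut-off for any of the three shuffles.

We prove Conjecture \ref{conj}, and determine the constants.

\begin{theorem}\label{three}
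Let $w_0=2.0888\ldots+7.4614\ldots i$ be a non-zero root of $e^w=1+w$ of least
real part.
\begin{enumerate}
\item[a.] The cyclic-to-random shuffle has a cut-off at
\[
 \frac{n\log n}{2(1+\Re w_0)}=(0.1618\ldots)\,n\log n.
\]
\item[b.] For fixed $p$, the overhand shuffle has a cut-off at
\[
 \frac{p^2}{2\pi^2(1-p)}\,n^2\log n.
\]
\item[c.] The Rudvalis shuffle has a cut-off at $\frac{1}{8\pi^2}n^3\log n$.
\end{enumerate}
\end{theorem}

All three parts follow from one general theorem. A permutation $\sigma$ moves
the card in position $x$ to position $\sigma x$. The condition which replaces
conjugation invariance is a generalized H\"older inequality.

\begin{definition}
A random permutation $\xi$, or its law, is \emph{$r$-local} if for all functions
$f_1,\dots,f_n$ from $[n]$ to $[0,\infty)$,
\begin{equation}\label{local}
 \E\prod_{x=1}^n f_x(\xi x)\le\prod_{x=1}^n\big(\E f_x(\xi x)^r\big)^{1/r}.
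\end{equation}
\end{definition}

The condition is mild. We will see that any product of independent random
permutations, each moving at most $s$ cards, is $7s$-local, regardless of the
number of factors or their laws.

In the next theorem $\mu$ should be thought of as the law of a \emph{round}, that
is, of about $\gamma^{-1}$ steps of the shuffle. Let $X_t$ have law $\mu^{*t}$.
Let $K(x,y)=\Prob(X_1x=y)$, and let $\varrho$ be the spectral radius of $K$ on
functions of mean zero. For $\lambda\vdash n$ set
$\hat\mu(\lambda)=\sum_\sigma\mu(\sigma)\rho^\lambda(\sigma)$, where
$\rho^\lambda$ is the corresponding irreducible unitary representation, and put
$k(\lambda)=n-\max(\lambda_1,\lambda_1')$. Let $\Omega_k$ be the set of
$k$-tuples of distinct positions.

\begin{theorem}\label{main}
For each $n$ let $\mu=\mu_n$ be a probability measure on $S_n$. Assume the
following.
\begin{enumerate}
\item[(H1)] $\mu$ is $r$-local with $r=n^{o(1)}$.
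\item[(H2)] $\sum_{x,y}K(x,y)^2\ll1$ and $\varrho\gg1$.
\item[(H3)] For each fixed $\epsilon>0$, all large $n$, all $1\le k\le n$ and
all $\vx,\vy\in\Omega_k$,
\[
 \Prob\big(X_{\lceil\epsilon\log n\rceil}\vx=\vy\big)\le n^{-(1-\epsilon)k}.
\]
\item[(H4)] There is a constant $c>0$ such that
$\|\hat\mu(\lambda)\|\le e^{-c(k(\lambda)+1)}$ for all $\lambda\ne(n)$.
\end{enumerate}
Then the walk has a cut-off at
\[
 t_*=\frac{\log n}{2\log(1/\varrho)},
\]
and the upper bound holds in $L^2$.
\end{theorem}

\begin{rem}
The proof gives neither the window nor the profile of the cut-off. The theorem
also does not contain the results on conjugacy classes of small support, for
which (H3) fails because of fixed points.
\end{rem}

No sharp constant appears in the hypotheses. Condition (H3) says that the cards
spread out roughly in a short time, and (H4) is the kind of bound that
comparison with random transpositions provides. Thus the theorem recovers the
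constant which comparison loses. Besides the three shuffles, it applies to
symmetric shuffles by bounded local moves on a box in any dimension, with no
assumption of translation invariance (Corollary \ref{box}).

If the cards moved independently, the norm of $\hat\mu(\lambda)^t$ would be about
$\varrho^{tk(\lambda)}$. To prove this for the true walk we need an error that
shrinks by a power of $n$ \emph{for each card}. We obtain it by sampling many
more cards than we need. Locality shows that the larger sample has small R\'enyi
divergence from an independent one. Averaging over its sub-samples then produces
the cancellation, since for independent cards the average is a degenerate
$U$-statistic. Revealing cards one at a time is an idea from Morris
\cite{morris}, and is also used in \cite{defant}. Inequalities of the form
\eqref{local} go back to Finner \cite{finner} and, for uniform permutations, to
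Carlen, Lieb and Loss \cite{CLL}.

We write $A\ll B$ or $A=O(B)$ when $|A|\le CB$ with $C$ independent of $n$.
Constants may change from line to line, and $n$ is always taken large in terms of
the fixed parameters.

\section{Fourier analysis and mixing times}

We use the standard facts on representations of $S_n$ from \cite{diaconis}. Let
$f^\lambda$ be the dimension of $\rho^\lambda$. Conjugating the partition
multiplies the representation by the sign. The upper bound lemma reads
\begin{equation}\label{ubl}
 4\|\mu^{*t}-U\|_{T.V.}^2\le\sum_{\lambda\ne(n)}f^\lambda
 \|\hat\mu(\lambda)^t\|_{\HS}^2,
\end{equation}
and the right side is the square of the $L^2$ distance.

Assume (H1)--(H4) throughout this section. By (H2) and (H4), $\varrho$ is bounded
away from $0$ and $1$, so that $t_*\asymp\log n$. Our substitute for a character
ratio bound is the following.

\begin{proposition}\label{norm_prop}
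Fix $0<\eta,\delta<1$. If $\alpha>0$ is fixed and sufficiently small, and
$u=\lceil\alpha\log n\rceil$, then for all $\lambda$ with
$1\le k(\lambda)\le n^{1-\eta}$,
\[
 \|\hat\mu(\lambda)^u\|\le\varrho^{(1-\delta)uk(\lambda)}.
\]
\end{proposition}

The dimensions in \eqref{ubl} are controlled by a short initial run of the walk.

\begin{proposition}\label{weight_prop}
Fix $\epsilon>0$ and let $m_0=\lceil\epsilon\log n\rceil$. For every $k\ge1$,
\[
 \sum_{k(\lambda)=k}f^\lambda\|\hat\mu(\lambda)^{m_0}\|_{\HS}^2
 \le2\binom nk n^{\epsilon k}.
\]
\end{proposition}

\begin{proof}[Deduction of the upper bound of Theorem \ref{main}]
Let $0<\delta<\frac13$ and $t=\lceil(1+4\delta)t_*\rceil$. With $c$ as in (H4),
fix $0<\eta<1$ so small that $e^{-2ct_*}\le n^{-3\eta}$. Then fix $\alpha$ as in
Proposition \ref{norm_prop}, and $\epsilon\le\min(\eta,\delta/2)$, both so small
that $u+m_0\le\delta t_*$.

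The sign representation contributes $o(1)$ to \eqref{ubl}, by (H4). By
Proposition \ref{weight_prop}, the partitions with $k(\lambda)=k\ge1$ contribute
at most
\[
 2\binom nk n^{\epsilon k}\max_{k(\lambda)=k}\|\hat\mu(\lambda)^{t-m_0}\|^2 .
\]
If $k>n^{1-\eta}$ then $\binom nk\le(en^\eta)^k$, and (H4) bounds this by
$2(en^{-\eta})^k$. If $k\le n^{1-\eta}$, we split the $t-m_0$ rounds into groups
of $u$, and Proposition \ref{norm_prop} gives
\[
 \|\hat\mu(\lambda)^{t-m_0}\|\le\varrho^{(1-\delta)(1+3\delta)t_*k}
 \le n^{-(1+\delta)k/2}.
\]
The contribution is then at most $2n^{-\delta k/2}$. The sum over $k$ tends to
zero.
\end{proof}

Both propositions are proved in Section \ref{upper_section}. The lower bound is
proved in Appendix \ref{lower_app}.

\section{Local measures on $S_n$}

For a probability measure $\nu$ on $S_n$, let $\nu_x$ be the law of $\sigma x$
under $\nu$. Let $D(\cdot\|\cdot)$ denote relative entropy. Part (1) of the next
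lemma is a case of the duality in \cite{CCE}.

\begin{lemma}\label{local_lemma}
\begin{enumerate}
\item $\mu$ is $r$-local if and only if, for every $\nu$,
\begin{equation}\label{entropy_form}
 \sum_xD(\nu_x\|\mu_x)\le rD(\nu\|\mu).
\end{equation}
\item A product of independent $r$-local permutations is $r$-local.
\item A random permutation that always moves at most $s$ cards is $7s$-local.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the variational formula
$\log\E_\mu e^{F}=\max_\nu(\E_\nu F-D(\nu\|\mu))$. If \eqref{local} holds, take
$f_x=(\nu_x/\mu_x)^{1/r}$ and $F=\sum_x\log f_x(\sigma x)$. Then
$\E_\mu e^F\le1$, which gives \eqref{entropy_form}. Conversely,
\eqref{entropy_form} shows that, for any positive $f_x$ and the same $F$,
\[
 \E_\nu F-D(\nu\|\mu)\le\frac1r\sum_x\big(\E_{\nu_x}\log f_x^r-
 D(\nu_x\|\mu_x)\big)\le\frac1r\sum_x\log\E_{\mu_x}f_x^r.
\]
This proves (1). For (2), apply \eqref{local} to the last factor conditionally on
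the others, and continue by induction.

For (3), let $B(a,b)=a\log\frac ab-a+b$. This function is non-negative, convex
and homogeneous, hence subadditive, and
$D(\nu\|\mu)=\sum_\sigma B(\nu(\sigma),\mu(\sigma))$. Suppose that card $x$ is
moved with probability $b\le\frac12$ under $\mu$, and with probability $a$ under
$\nu$. Then
\[
 B(1-a,1-b)\le\frac{(a-b)^2}{1-b}\le2(a-b)^2\le4B(a,b).
\]
By subadditivity,
$D(\nu_x\|\mu_x)\le5\sum_{\sigma x\ne x}B(\nu(\sigma),\mu(\sigma))$. Summed over
these $x$, this is at most $5sD(\nu\|\mu)$. There are at most $2s$ other cards,
and each contributes at most $D(\nu\|\mu)$.
\end{proof}

Given a random permutation $\xi$, let $\kappa_\xi$ be the uniform probability
measure on its graph $\{(x,\xi x)\}\subset[n]^2$, and let $\kappa=\E\kappa_\xi$.
Our main technical result bounds the fluctuation of $\kappa_\xi$ against an
arbitrary bounded function of many pairs.

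\begin{theorem}\label{decorrelation}
Fix $0<\eta<1$. Let $\xi$ be $r$-local with $r\le n^{\eta/8}$, and suppose that
$\Prob(\xi x=y)\ge\frac1{2n}$ for all $x,y$. Then for $1\le k\le n^{1-\eta}$ and
every $h:([n]^2)^k\to\bC$ with $|h|\le1$,
\[
 \E\left|\int h\,d(\kappa_\xi-\kappa)^{\otimes k}\right|\le n^{-\eta^2k/40}.
\]
\end{theorem}

The value of the exponent is unimportant. What matters is that it is
proportional to $k$.

\section{Proof of Theorem \ref{decorrelation}}

Set $b=\lfloor n^{\eta/4}\rfloor$, $m=kb$ and $\theta=\eta/4$. We compare two
laws for a sequence $(x_i,y_i)_{i\le m}$ of points of $[n]^2$. Under $P$, the
$x_i$ are independent and uniform, independent of $\xi$, and $y_i=\xi x_i$. Under
$Q$, the points are independent with law $\kappa$. The likelihood ratio of the
first $j$ points is
\[
 \Lambda_j=\frac{\Prob(E_j)}{\prod_{i\le j}\Prob(\xi x_i=y_i)},\qquad
 E_j=\{\xi x_i=y_i\text{ for all }i\le j\},
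\]
where the probabilities refer to $\xi$ alone, the points being held fixed.

\begin{lemma}\label{renyi}
We have $\E_Q\Lambda_m^{1+\theta}\le4^k$.
\end{lemma}

\begin{proof}
Fix the first $j$ points, with $\Lambda_j>0$. Then
$\Lambda_{j+1}=\Lambda_j\,\ell(x_{j+1},y_{j+1})$, where
\[
 \ell(x,y)=\frac{\Prob(\xi x=y\mid E_j)}{\Prob(\xi x=y)}\le2n,\qquad
 \int\ell\,d\kappa=1.
\]
Suppose that $\Lambda_j\ge(2n)^{-m}$, so that $\Prob(E_j)\ge(2n)^{-2m}$. Applying
\eqref{entropy_form} to the law of $\xi$ given $E_j$, we obtain
\[
 \int\ell\log\ell\,d\kappa\le\frac rn\log\frac1{\Prob(E_j)}
 \le\frac{2rm\log2n}{n}.
\]
For $0\le z\le2n$,
\[
 z^{1+\theta}-1-(1+\theta)(z-1)\le2(2n)^\theta(z\log z-z+1),
\]
as one sees by comparing second derivatives, both sides vanishing to second order
at $z=1$. Hence
\[
 \int\ell^{1+\theta}d\kappa\le1+\delta,\qquad
 \delta=\frac{4(2n)^\theta rm\log2n}{n}.
\]

It follows by induction that the sequences with $\Lambda_j\ge(2n)^{-m}$ for all
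$j<m$ contribute at most $(1+\delta)^m$ to $\E_Q\Lambda_m^{1+\theta}$. Every other
sequence has $\Lambda_m\le1$, since each new point multiplies the ratio by at
most $2n$. Finally,
\[
 m\delta\ll k\cdot n^{\eta/4}\,n^{\eta/8}\,\frac{kb^2}{n}\log n
 \le kn^{-\eta/8}\log n,
\]
so $m\delta\le k$, and the expectation is at most $1+e^k\le4^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decorrelation}]
For $a_1,\dots,a_k\in[n]^2$ put
\[
 h^\circ(a_1,\dots,a_k)=\int h\,d\bigotimes_{i=1}^k(\delta_{a_i}-\kappa).
\]
This is the orthogonal projection of $h$, in $L^2(\kappa^{\otimes k})$, onto the
functions with mean zero in each variable. Also $|h^\circ|\le2^k$.

Divide the $m$ sample points into $k$ groups of size $b$. Let $S$ be the average
of $h^\circ$ over the $b^k$ ways of taking the $i$th argument from the $i$th
group. Under $P$, given $\xi$, the points are independent with law $\kappa_\xi$.
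Therefore
\[
 \E_P[S\mid\xi]=\int h\,d(\kappa_\xi-\kappa)^{\otimes k},
\]
and it suffices to bound $\E_P|S|$.

Under $Q$ the $b^k$ terms of $S$ are orthogonal, so $\E_Q|S|^2\le b^{-k}$. With
$q=1+\frac1\theta\in[2,8/\eta]$ we get $\E_Q|S|^q\le2^{kq}b^{-k}$. By H\"older's
inequality and Lemma \ref{renyi},
\[
 \E_P|S|=\E_Q\Lambda_m|S|\le4^k\cdot2^kb^{-k/q}
 \le\big(9n^{-\eta^2/32}\big)^k\le n^{-\eta^2k/40}.\qedhere
\]
\end{proof}

\section{Proof of the upper bound for Theorem \ref{main}}\label{upper_section}

Recall Young's rule. If $\nu\vdash n$ has $\nu_1=n-k$, then $\rho^\nu$ does not
occur in the functions on $[n]^{k-1}$. It occurs in the functions on $\Omega_k$
with multiplicity $f^{\nu^*}$, where $\nu^*$ is $\nu$ with its first row removed.
Also $f^\nu\le\binom nkf^{\nu^*}$. Each $\lambda$ with $k(\lambda)=k$ has
$\rho^\lambda\cong\psi\otimes\rho^\nu$ for such a $\nu$, with $\psi=1$ or
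$\psi=\sgn$.

\begin{proof}[Proof of Proposition \ref{weight_prop}]
For either choice of $\psi$, consider the matrix on $\Omega_k$ with entries
$\E[\psi(X_{m_0})1(X_{m_0}\vx=\vy)]$. By (H3), the square of its Hilbert--Schmidt
norm is at most $|\Omega_k|n^{-(1-\epsilon)k}\le n^{\epsilon k}$. Decompose it into
irreducibles, use $f^\nu\le\binom nkf^{\nu^*}$, and add the two choices of $\psi$.
\end{proof}

Since $K$ need not be normal, we must check that its powers decay at the rate of
its spectral radius. Let $J$ be the matrix with all entries $\frac1n$. The
argument below is taken from \cite{gil}.

\begin{lemma}\label{one_card}
Under \textup{(H2)}, $\|(K-J)^m\|\le\varrho^m\exp(O(m^{2/3}))$.
\end{lemma}

\begin{proof}
In a suitable orthonormal basis $K-J=\Delta+\Sigma$, where $\Delta$ is diagonal
with $\|\Delta\|\le\varrho$, and $\Sigma$ is strictly upper triangular with
$\|\Sigma\|_{\HS}\le C$. Let $|\Sigma|$ be the matrix of absolute values, and let
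$s_i$ be the squared length of its $i$th row. By Cauchy--Schwarz,
$|(|\Sigma|v)_i|^2\le s_i\sum_{l>i}|v_l|^2$. Iterating this,
\[
 \||\Sigma|^j\|^2\le\sum_{i_1<\dots<i_j}s_{i_1}\cdots s_{i_j}\le\frac{C^{2j}}{j!}.
\]
Each term of $(\Delta+\Sigma)^m$ with $j$ factors $\Sigma$ is dominated entrywise
by $\varrho^{m-j}|\Sigma|^j$. Hence
\[
 \|(K-J)^m\|\le\varrho^m\sum_{j\ge0}\frac{(Cm/\varrho)^j}{(j!)^{3/2}}
 \le\varrho^m\exp\left(\tfrac32(Cm/\varrho)^{2/3}\right).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{norm_prop}]
Take $\alpha$ so small that $\varrho^u\ge n^{-\eta^2/40}$. Note that
$\varrho^u\le n^{-c\alpha}$. Let $\epsilon>0$ be small in terms of $\alpha$ and
$\delta$, and put $m_0=\lceil\epsilon\log n\rceil$ and $m=u-2m_0$. Implied
constants below do not depend on $\epsilon$.

By (H3), the rows and columns of $K^{m_0}$ have squared length at most
$n^{\epsilon-1}$. Since $K^m-J=K^{m_0}(K-J)^{m-2m_0}K^{m_0}$, Lemma
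\ref{one_card} gives
\begin{equation}\label{beta}
 \beta:=\max_{x,y}|nK^m(x,y)-1|\le n^{O(\epsilon)}\varrho^u.
\end{equation}
In particular $\beta\le\frac12$. By Lemma \ref{local_lemma}, Theorem
\ref{decorrelation} therefore applies to $\xi=X_m$.

Let $k=k(\lambda)$ and write $\rho^\lambda\cong\psi\otimes\rho^\nu$ as above. Let
$V$ be the $\nu$-isotypic subspace of $L^2([n]^k)$, taken with the uniform
probability measure. As $\rho^\nu$ does not occur in $L^2([n]^{k-1})$, functions
in $V$ have mean zero in each variable and vanish off $\Omega_k$. Define
\[
 \cT F(\vx)=\E[\psi(X_1)F(X_1\vx)].
\]
Then $\cT$ and $\cT^*$ preserve $V$, and $\|\hat\mu(\lambda)^u\|$ is the norm of
$\cT^u$ on $V$. For $F\in V$ and $\vx\in\Omega_k$, (H3) gives
\[
 |\cT^{m_0}F(\vx)|^2\le\sum_{\vy}\Prob(X_{m_0}\vx=\vy)|F(\vy)|^2
 \le n^{\epsilon k}\|F\|_2^2,
\]
and the same holds for $\cT^*$. Consequently
\begin{equation}\label{to_sup}
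 \|\hat\mu(\lambda)^u\|\le n^{\epsilon k}\sup\big\{|\langle\cT^mG,F\rangle|:
 F,G\in V,\ |F|,|G|\le1\big\}.
\end{equation}

For such $F,G$ we have
\[
 \langle\cT^mG,F\rangle=\E\left[\psi(\xi)\int\overline{F(\vx)}G(\vy)\,
 d\kappa_\xi^{\otimes k}\right].
\]
Write $\kappa_\xi=\kappa+(\kappa_\xi-\kappa)$ and expand the tensor power.
Consider a term with $\kappa_\xi-\kappa$ in $j$ of the coordinates and $\kappa$ in
the others. Since $G$ has mean zero in each variable, we may replace each
$\kappa$ by its difference with the uniform measure on $[n]^2$. This difference
has total mass at most $\beta$ in absolute value. Integrating out those $k-j$
coordinates leaves a non-random function of $j$ pairs, bounded by $\beta^{k-j}$.
By Theorem \ref{decorrelation} the term is at most
$\beta^{k-j}n^{-\eta^2j/40}$, and this is also true for $j=0$. Summing over all
terms,
\[
 |\langle\cT^mG,F\rangle|\le\big(\beta+n^{-\eta^2/40}\big)^k.
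\]
With \eqref{beta} and \eqref{to_sup} this gives
$\|\hat\mu(\lambda)^u\|\le(n^{O(\epsilon)}\varrho^u)^k$. As
$\varrho^u\le n^{-c\alpha}$, the proposition follows on taking $\epsilon$ small.
\end{proof}

In the next two sections we verify (H1)--(H4) for the shuffles of Theorem
\ref{three}. The values of $\varrho$ are computed in Appendix \ref{eigen_app}. The
distance from $U$ cannot increase with time, and $t_*\to\infty$, so a cut-off
measured in rounds is also a cut-off measured in steps.

\section{The overhand and Rudvalis shuffles}

Here the hypotheses come from comparison with random transpositions. Identify
the positions with the box $[\ell]^d$, where $n=\ell^d$ and $d$ is fixed. An
inequality $A\succeq B$ in the group algebra is to hold in every unitary
representation. For an edge $e$ of the box, let $\tau_e$ be the corresponding
transposition, and set
\[
 P_e=\frac{1+\tau_e}2,\qquad H=\sum_e(1-P_e).
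\]
For an integer $1\le M\le\log n$, cut the box into $M^d$ sub-boxes with sides
$\lfloor\ell/M\rfloor$ or $\lceil\ell/M\rceil$. Let $\Gamma_M$ be the group of
permutations preserving each sub-box. An irreducible representation of
$\Gamma_M$ is given by a partition $\nu(B)\vdash|B|$ for each sub-box $B$. We call
$\sum_B(|B|-\nu(B)_1)$ its \emph{level}, and write $\cN_M$ for the central element
of $\bC[\Gamma_M]$ that acts as the level.

\begin{lemma}\label{compare}
We have $H\succeq c(M/\ell)^2\cN_M$ for a constant $c>0$.
\end{lemma}

\begin{proof}
By Frobenius' formula (see \cite{DS}), the sum of the transpositions of $B$ acts on
$\rho^\nu$ as the sum of the contents of $\nu$, which is at most
$\frac12|B|(\nu_1-1)$. Hence
\[
 \cN_M\preceq\sum_B\frac2{|B|}\sum_{\{x,y\}\subset B}(1-(x\,y)).
\]
Now argue as in \cite{DSC}. If $x$ and $y$ are joined by a path of length $j$,
then $(x\,y)$ is a word in which each $\tau_e$ of the path appears at most twice.
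By Cauchy--Schwarz, $1-(x\,y)\preceq4j\sum_e(1-\tau_e)$, summed over the path. Use
paths that correct one coordinate at a time. They have length $O(\ell/M)$, and
each edge lies on $O((\ell/M)^{d+1})$ of them, while $|B|\asymp(\ell/M)^d$.
\end{proof}

\begin{proposition}\label{smoothing}
Let $w$ be a probability measure on $S_n$, let $W=\sum w(\sigma)\sigma$, and let
$T\ge1$ be an integer. Suppose that, for a constant $c>0$ and all
$1\le M\le\log n$,
\begin{equation}\label{N}
 1-W^*W\succeq\frac{cM^2}T\cN_M,\qquad1-WW^*\succeq\frac{cM^2}T\cN_M.
\end{equation}
Then $\mu=w^{*T}$ satisfies \textup{(H3)}, \textup{(H4)} and the first condition
of \textup{(H2)}.
\end{proposition}

\begin{proof}
Taking $M=1$ gives $\|\hat\mu(\lambda)\|\le e^{-c(n-\lambda_1)/2}$, which implies
(H4).

On $\bC^n$, $\cN_M$ is a projection of corank $M^d$. So all but $M^d$ of the
singular values $s_i$ of $W$ on $\bC^n$ satisfy $s_i^2\le1-cM^2/T$. By Horn's
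inequality for the singular values of a product \cite{bhatia},
\[
 \|K\|_{\HS}^2\le\sum_is_i^{2T}\le1+\sum_{M\le\log n}(M+1)^de^{-cM^2}
 +ne^{-c\lfloor\log n\rfloor^2}\ll1.
\]

For (H3) we use a Nash argument on $\Omega_k$, with counting measure. Take
$M=\lfloor\log n\rfloor$, and let $\Pi$ be the projection onto the levels at most
$\epsilon k$. Each irreducible representation of $\Gamma_M$ of such a level occurs
in $(\bC^n)^{\otimes\lfloor\epsilon k\rfloor}$. The squares of their dimensions
therefore sum to at most $n^{2\epsilon k}$. By the character formula for $\Pi$, its
entries are at most $n^{2\epsilon k}$ times the probability that a uniform element
of $\Gamma_M$ takes $\vx$ to $\vy$. Since $a(a-1)\cdots(a-j+1)\ge(a/e)^j$ for
$j\le a$, this gives
\[
 |\Pi(\vx,\vy)|\le\Theta:=n^{2\epsilon k}(CM^d/n)^k.
\]
Thus $\langle\Pi f,f\rangle\le\Theta$ for every probability vector $f$. As
$\cN_M\succeq\epsilon k(1-\Pi)$, \eqref{N} gives
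\[
 \|Wf\|_2^2-\Theta\le(1-\beta)(\|f\|_2^2-\Theta),\qquad
 \beta=\min(1,c\epsilon kM^2/T).
\]
The vector $Wf$ is again a probability vector. Iterating, we find
$\|W^T\delta_\vx\|_2^2\le\Theta+e^{-c\epsilon kM^2}\le n^{-(1-3\epsilon)k}$, and the
same holds for $W^*$. By Cauchy--Schwarz,
$\Prob(X_2\vx=\vy)\le n^{-(1-3\epsilon)k}$. Further rounds do not increase the
maximum, and $\epsilon$ is arbitrary.
\end{proof}

\begin{corollary}\label{box}
Let $w$ be a symmetric measure on permutations of $[\ell]^d$ whose supports have
bounded diameter. Suppose that $w(\mathrm{id})\gg1$, that $w(\tau_e)\gg\frac1n$ for
every edge $e$, and that each position is moved with probability $O(\frac1n)$.
Then the walk generated by $w$ has a cut-off at $\frac{\log n}{2\gamma}$, where
$\gamma$ is the spectral gap of a single card.
\end{corollary}

\begin{proof}
Take $T=n\ell^2$. Lemma \ref{local_lemma} gives (H1). We have
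$1-W^2\succeq2w(\mathrm{id})(1-W)\succeq cH/n$, so Lemma \ref{compare} gives
\eqref{N}. Testing the Dirichlet form on a coordinate function shows that
$\gamma\ll1/T$. Hence $\varrho=(1-\gamma)^T\gg1$, and Theorem \ref{main} applies.
\end{proof}

From now on $d=1$. The two remaining shuffles move many cards in one sweep, and
for them we use the detectability lemma, in the form given in \cite{AAV}.

\begin{lemma}\label{detect}
Let $P_1,\dots,P_m$ be orthogonal projections, each commuting with all but at
most two of the others. If $v'=P_m\cdots P_1v$, then
\[
 \sum_i\|(1-P_i)v'\|^2\le4(\|v\|^2-\|v'\|^2).
\]
\end{lemma}

\begin{proof}
Put $v_j=P_j\cdots P_1v$, so that $(1-P_i)v_i=0$. Passing from $v_{j-1}$ to $v_j$
does not increase $\|(1-P_i)\,\cdot\,\|$ if $P_j$ commutes with $P_i$. Otherwise it
increases it by at most $\|v_j-v_{j-1}\|$. The sum is therefore at most
$4\sum_j\|v_j-v_{j-1}\|^2=4(\|v\|^2-\|v'\|^2)$.
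\end{proof}

Let $\phi(z)=z/(1+z)$, an operator monotone function. Since
$M^2\cN_M/n^2\preceq1$, Lemma \ref{compare} gives
$\phi(H)\succeq cM^2\cN_M/n^2$. To obtain \eqref{N} with $T=n^2$, it is thus enough
to prove
\begin{equation}\label{phi}
 1-W^*W\succeq c\phi(H),\qquad1-WW^*\succeq c\phi(H).
\end{equation}

\begin{proof}[Proof of Theorem \ref{three} part c.]
Let $w$ be the law of $n$ steps. Moving the $n$ rotations past the transpositions
shows that $W$ is the product of the projections $\frac{1+\tau}2$ over the $n$
edges of the cycle. So $w$ is $14$-local. By Lemma \ref{detect},
$W^*(1+\frac H4)W\preceq1$, which is equivalent to
$WW^*\preceq(1+\frac H4)^{-1}$. The same holds with $W$ and $W^*$ interchanged,
and \eqref{phi} follows. A round consists of $n^3$ steps, and
$\varrho\to e^{-4\pi^2}$ by Lemma \ref{eigen}. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three} part b.]
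Modify the shuffle by leaving packets of more than $\log^2n$ cards unreversed.
With probability $1-o(1)$ this changes nothing in the first $n^3$ steps. Let $w$
be the law of one modified step. It is supported on involutions, so $W=W^*$.

Finner's inequality \cite{finner} states that
$\E\prod F_x\le\prod(\E F_x^r)^{1/r}$ when the $F_x\ge0$ are functions of
independent variables, each variable entering at most $r$ of them. The new
position of a card depends only on the cuts within distance $O(\log^2n)$ of it.
Hence $w$ is $O(\log^2n)$-local.

Let $\Pi_0$ and $\Pi_1$ be the products of the $P_e$ over the edges
$e=\{x,x+1\}$ with $x$ even and odd, respectively. Call an even edge
\emph{isolated} if on both sides of it there is a cut or an end of the deck. Each
even edge is isolated with probability at least $p^2$. Condition on all gaps
except those inside isolated even edges. The conditional mean of the step is then
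a permutation multiplied by $\prod_e(p+(1-p)\tau_e)$, the product being over the
isolated edges. Diagonalizing the even $\tau_e$ simultaneously, and using
convexity of the squared norm, we obtain
\[
 \|v\|^2-\|Wv\|^2\ge p^2\big(1-(2p-1)^2\big)\|(1-\Pi_0)v\|^2.
\]
The same holds for $\Pi_1$.

Set $a=\|(1-\Pi_0)v\|+\|(1-\Pi_1)v\|$ and $v'=\Pi_1\Pi_0v$. Then $\|v-v'\|\le a$
and $\|v\|^2-\|v'\|^2\le2a^2$, so $\langle Hv',v'\rangle\le8a^2$ by Lemma
\ref{detect}. Since $\phi(H)$ is bounded both by $1$ and by $H$,
\[
 \langle\phi(H)v,v\rangle\le2\|v-v'\|^2+2\langle Hv',v'\rangle\le18a^2
 \ll\|v\|^2-\|Wv\|^2.
\]
This is \eqref{phi}. A round consists of $n^2$ steps, and
$\varrho\to\exp(-\pi^2(1-p)/p^2)$ by Lemma \ref{eigen}. Now apply Theorem
\ref{main}.
\end{proof}

\section{The cyclic-to-random shuffle}

A round now consists of $n$ steps. Step $t$ is the transposition $(L_t\,R_t)$,
where $L_t\equiv t\bmod n$ and the $R_t$ are independent and uniform. We say that
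the card at $L_t$ is \emph{thrown} and that the card at $R_t$ is \emph{picked}.
Either card is \emph{involved} in the step. Every card is involved at least once
in each round.

A card that has been picked sits at a position already scanned, and cannot be
thrown again in that round. So if a card is thrown $j+1$ times in a round, its
first $j$ destinations are strictly increasing, which has probability at most
$1/j!$. In particular, the expected number of throws of a card in a round is at
most $e$.

The only hypothesis which needs work is (H3). We treat few cards and many cards
separately. In both lemmas $m=\lceil\epsilon\log n\rceil$, with $0<\epsilon<\frac14$
fixed.

\begin{lemma}\label{few}
There is $\delta=\delta(\epsilon)>0$ such that
$\Prob(X_m\vx=\vy)\le n^{-(1-2\epsilon)k}$ for $1\le k\le\delta n$ and
$\vx,\vy\in\Omega_k$.
\end{lemma}

\begin{proof}
Mark the $k$ cards that start at $\vx$. For each marked card and each round,
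prepare an independent list of uniform positions to serve as the destinations of
its throws. This dominates the total number of throws of marked cards by a sum of
$km$ independent variables $N$ with $\Prob(N>j)\le1/j!$. The total number of picks
of marked cards is binomial, with mean $km$. Since $n^{-k}\ge e^{-km/\epsilon}$,
there is $A=A(\epsilon)$ such that each total is at most $Akm$, except with
probability $n^{-k}$.

Call a step \emph{private} to a marked card if it involves that card and no
other marked card. If more than $\epsilon k$ marked cards have no private step,
then at least $\epsilon km/2$ throws of marked cards land on another marked card.
Given the past, each throw does so with probability at most $\delta$. The
probability that this happens within the first $Akm$ throws is at most
$2^{Akm}\delta^{\epsilon km/2}$, which is at most $n^{-k}$ for small $\delta$.

Let $\mathcal G$ be the set of sequences $R=(R_t)_{t\le mn}$ that avoid these three
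exceptional events and have $X_m\vx=\vy$. For each $R\in\mathcal G$, choose
$k'=\lceil(1-\epsilon)k\rceil$ marked cards, and a private step for each. At each
chosen step, replace $R_t$ by an arbitrary position which, under $R$, holds no
marked card at that moment. This produces at least $(n-k)^{k'}$ sequences $R'$.

We make a record of the chosen steps as follows. If a chosen card is thrown at
its step, we record the number of its throws up to and including that step.
Otherwise it is picked, and we record the number of its picks from that step
onwards. The recorded numbers sum to at most $2Akm$. So there are at most
$2^k\binom{2Akm+k}{k}=n^{o(k)}$ possible records.

We claim that $R'$ and the record determine $R$. A chosen card is not involved in
the step chosen for any other card, under either the old or the new value of
$R_t$. Following it forwards from $\vx$ with $R'$ therefore gives its true
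trajectory until just before its own chosen step. Following it backwards from
$\vy$ gives its true trajectory until just after that step. The record identifies
the step, from the first trajectory in the case of a throw and from the second in
the case of a pick. The positions of the card before and after the step then give
$R_t$. This proves the claim.

It follows that $|\mathcal G|(n-k)^{k'}\le n^{mn+o(k)}$, and so
\[
 \Prob(X_m\vx=\vy)\le n^{-(1-\epsilon-o(1))k}+3n^{-k}.\qedhere
\]
\end{proof}

\begin{lemma}\label{many}
For every $\sigma\in S_n$, $\Prob(X_m=\sigma)\le n^{-(1-4\epsilon)n}$.
\end{lemma}

\begin{proof}
Consider one round, and add the edges $\{t,R_t\}$ to a graph on $[n]$ in the
order $t=1,\dots,n$. Call step $t$ \emph{closing} if $R_t$ is already in the
component of $t$. Each component of the final graph has as many edges as
vertices, and so contains exactly one closing step. If there are more than
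$\epsilon n$ closing steps, then at least $\epsilon n/2$ of them close a component
of size at most $2/\epsilon$. Given the past, each step does this with
probability at most $2/(\epsilon n)$. The event therefore has probability at most
$2^n(2/(\epsilon n))^{\epsilon n/2}\le n^{-\epsilon n/3}$.

We count the sequences $R$ with a given product and at most $\epsilon n$ closing
steps. There are at most $2^nn^{\epsilon n}$ choices for these steps and their
values. Deleting a factor changes a product by a transposition, so there are at
most $n^{2\epsilon n}$ possibilities for the product $\pi$ of the other steps. The
edges of those steps form a forest, whose trees span the cycles of $\pi$.

If each cycle is drawn on a circle in its cyclic order, these edges do not cross.
This is well known \cite{GY}, and follows by induction, since removing the last
factor splits a cycle into two arcs. The number of non-crossing graphs on $j$
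points of a circle is at most $C^j$, so there are at most $C^n$ forests. Each tree
contains exactly one closing vertex, and for every other vertex $t$ of the tree,
$R_t$ is the neighbour of $t$ in the direction of that vertex. Thus these data
determine $R$.

We have shown that $\mu=\mu'+\mu''$ with non-negative parts, where
$\max\mu'\le C^nn^{3\epsilon n-n}$ and $\mu''$ has mass at most
$n^{-\epsilon n/3}$. Hence
\[
 \max\mu^{*m}\le m\max\mu'+n^{-\epsilon mn/3}\le n^{-(1-4\epsilon)n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{three} part a.]
By Lemma \ref{local_lemma}, $\mu$ is $14$-local.

A card ends a round at $y$ only if it is picked at step $y$ or is thrown to $y$.
Hence $K(x,y)\le(1+e)/n$. By Lemma \ref{eigen}, $\varrho\to e^{-1-\Re w_0}$. This
gives (H2).

Lemma \ref{few} gives (H3) for $k\le\delta n$. For $k>\delta n$, use Lemma
\ref{many} with $\epsilon\delta/4$ in place of $\epsilon$, and sum over the
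$(n-k)!\le n^{n-k}$ permutations that take $\vx$ to $\vy$. The resulting bound is
$n^{-k+\epsilon\delta n}\le n^{-(1-\epsilon)k}$. Further rounds do not increase the
maximum.

Finally, one step acts on $\rho^\lambda$ as a self-adjoint operator with
eigenvalues $(1+j)/n$, where $j$ runs over the contents of the removable boxes of
$\lambda$ \cite{FOW}. Its norm is at most $1-k(\lambda)/n$, and for the sign
representation it is $1-2/n$. This gives (H4), and Theorem \ref{main} applies.
\end{proof}

\appendix

\section{Proof of the lower bound in Theorem \ref{main}}\label{lower_app}

We use the statistic of \cite{MPS}, with locality supplying the variance bound.
Let $Kg=zg$, where $g$ has mean zero, $|z|=\varrho$ and $\max|g|=1$. With
$m_0=\lceil\epsilon\log n\rceil$, (H3) gives
\[
 \varrho^{m_0}=\max|K^{m_0}g|\le n^{(\epsilon-1)/2}\Big(\sum_x|g(x)|^2\Big)^{1/2}.
\]
Since $\epsilon$ is arbitrary, $\sum_x|g(x)|^2\ge n^{1-o(1)}$.

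Set $\Phi(\sigma)=\sum_x\overline{g(x)}g(\sigma x)$. Under $U$ its mean is zero.
For $t\le(1-\delta)t_*$,
\[
 |\E\Phi(X_t)|=\varrho^t\sum_x|g(x)|^2\ge n^{(1+\delta)/2-o(1)}.
\]
If $\xi$ is $r$-local and $Y=\sum_xh_x(\xi x)$ with $h_x$ real and $|h_x|\le1$, then
\eqref{local} and Hoeffding's lemma give $\E e^{a(Y-\E Y)}\le e^{a^2rn/2}$ for all
real $a$. So $Y$ has variance at most $rn$.

The walk $X_t$ is $n^{o(1)}$-local. The measure $U$ is $14$-local, being the law of
$\prod_j(j\,R_j)$ with the $R_j$ independent and uniform on $[j]$. Thus $\Phi$ has
variance at most $n^{1+o(1)}$ under both laws. By Chebyshev's inequality, the set
$\{|\Phi|>n^{1/2+\delta/4}\}$ has probability $1-o(1)$ under $\mu^{*t}$ and
probability $o(1)$ under $U$. \qed

\section{The eigenvalues of a single card}\label{eigen_app}

The roots used below for the cyclic-to-random and Rudvalis shuffles were found in
\cite{MPS} and \cite{wilson_rudvalis}. We need to know that no other eigenvalue is
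larger.

\begin{lemma}\label{eigen}
As $n\to\infty$, $\varrho$ tends to
\begin{enumerate}
\item[a.] $e^{-1-\Re w_0}$ for $n$ steps of the cyclic-to-random shuffle;
\item[b.] $\exp(-\pi^2(1-p)/p^2)$ for $n^2$ steps of the modified overhand
shuffle;
\item[c.] $e^{-4\pi^2}$ for $n^3$ steps of the Rudvalis shuffle.
\end{enumerate}
\end{lemma}

\begin{proof}
a. Rotate the deck after each step, so that the scanned position is always $0$. A
card at $0$ moves to a uniform position. A card at $i\ne0$ moves to $i-1$ with
probability $1-\frac1n$, and to $n-1$ otherwise. The matrix $K$ is the $n$th power
of this kernel. An eigenfunction $g$ of mean zero with eigenvalue
$(1-\frac1n)z\ne0$ satisfies $g(0)=0$ and
\[
 zg(i)=g(i-1)+\frac{g(n-1)}{n-1},\qquad1\le i\le n-1.
\]
This system has a non-zero solution exactly when $\sum_{j=0}^{n-1}z^{-j}=n$.
Summing the equations shows that the solution has mean zero if $z\ne1$, and for
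$z=1$ it visibly does not.

Write $z=e^{-w/n}$ with $|\Im w|\le\pi n$. The non-zero eigenvalues of $K-J$ are
then the numbers $(1-\frac1n)^ne^{-w}$ with
\[
 e^w-1=n(e^{w/n}-1),\qquad w\ne0.
\]
Such roots have $\Re w\ge0$, since $|z|\le1$. If $\Re w$ is bounded, then
$n|e^{w/n}-1|\gg|w|$, so $w$ is bounded. By Hurwitz's theorem the bounded roots
converge to those of $e^w=1+w$. The origin is a double root of both equations, so
no other root approaches it. The claim follows.

b. Let $Q$ be the one-step kernel of a card, and $\gamma$ its spectral gap. The
kernel is symmetric, and $Q(x,x)\ge p^2$, so $\varrho=(1-\gamma)^{n^2}$ provided
$\gamma\to0$. Away from the ends of the deck, the displacement of a card has, up
to a negligible error, the law of $G-G'$. Here $G,G'$ are independent with
$\Prob(G=j)=p(1-p)^j$ for $j\ge0$. This law has variance $v=2(1-p)/p^2$. The
displacement has a uniform exponential tail at every position. The test function
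$\cos(\pi(x-\frac12)/n)$ gives $n^2\gamma\le\frac12\pi^2v+o(1)$.

For the reverse inequality, let $g$ be a real eigenfunction for $1-\gamma$ with
$\sum g^2=n$, so that
\[
 \gamma=\frac1{2n}\sum_{x,y}Q(x,y)(g(x)-g(y))^2.
\]
Since $Q(x,x+1)\ge p^2(1-p)$, the linear interpolations of $x/n\mapsto g(x)$ are
bounded in $H^1[0,1]$. Any subsequence has a further subsequence converging weakly
to some $F$ with $\int F=0$ and $\int F^2=1$. For fixed $j$, the differences
$n(g(x+j)-g(x))$ then converge weakly to $jF'$. By lower semicontinuity and
Wirtinger's inequality,
\[
 \liminf n^2\gamma\ge\frac12\sum_jj^2\,\Prob(G-G'=j)\int F'^2\ge\frac{\pi^2v}2.
\]

c. A card at $i$ moves to $i-1$ for $2\le i\le n-1$. A card at $1$ or at $n$ moves
to $n-1$ or to $n$, with equal probabilities. The non-zero eigenvalues are thus
the roots of $z^{n-2}(2z-1)=1$, and the eigenvalue $1$ is simple. If
$|z|=1-O(n^{-3})$, then $|2z-1|=1+O(n^{-2})$, which forces $z=e^{w/n}$ with $w$
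bounded. For such $w$, taking logarithms turns the equation into
\[
 w-\frac{w^2}{n^2}+O(n^{-3})=2\pi ij,\qquad j\in\mathbb{Z}.
\]
For each fixed $j$ there is exactly one root. It is $w=0$ when $j=0$, and in general
$\Re w=-4\pi^2j^2n^{-2}+O(n^{-3})$. Hence $|z|^{n^3}\to e^{-4\pi^2j^2}$, and the
largest non-trivial value comes from $j=\pm1$.
\end{proof}

\end{document}
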